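\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Amp}{\mathcal{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Aff}{\mathrm{Aff}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Projective Transformations of Subriemannian Manifolds]
{The Projective Lichnerowicz--Obata Conjecture for Subriemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The projective Lichnerowicz--Obata conjecture says that, outside constant positive curvature, a connected group which preserves the unparametrized geodesics of a complete manifold is affine. We prove it, with no exceptional case, for all complete subriemannian manifolds which are not Riemannian. More precisely, the projective group modulo the affine group is trivial, $\Z/2$, or $\Z$. All three occur, and we determine the simply connected manifolds of the last kind.
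\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a Riemannian manifold is projective if it sends geodesics to reparametrized geodesics. It is affine if the reparametrizations are affine. The round sphere has many projective transformations which are not affine, since $SL(n+1,\Real)$ permutes its great circles. Lichnerowicz and Obata conjectured that constant positive curvature is the only way in which a connected group can act projectively, but not affinely, on a complete manifold. This was proved by Matveev \cite{Ma1}, following work of Solodovnikov \cite{So}. On closed manifolds, the index of the affine group in the projective group was bounded in \cite{Zeg,Ma2}.

For subriemannian manifolds, the existing theory is local. Pairs of metrics with the same geodesics were classified by Zelenko \cite{Zel} on contact and quasi-contact distributions. Jean, Maslovskaya, and Zelenko \cite{JMZ1,JMZ2} found a quadratic first integral and proved generic rigidity theorems. The closest result to ours is that of Sinkule and Zelenko \cite{SZ}, which extends \cite{LZ}. It classifies such pairs on distributions of step two, near the points where the eigenvalues of one metric relative to the other have constant multiplicities.

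These results do not decide the global question, even in step two. A group produces a whole family of metrics, which must be put into normal form simultaneously. The points where eigenvalues collide cannot be discarded, and completeness has to be used. To our knowledge, the subriemannian conjecture was known only in cases where it follows from local rigidity.

The Riemannian proofs start from a linear equation written with the Levi-Civita connection, which is not available here. We use Jacobi curves instead, following Agrachev and Lee \cite{AgLe}. They obtain measure contraction by describing the Jacobi curve with symmetric matrices and comparing these matrices and their inverses. Here the same kind of comparison gives a positive definite inner product. All operators coming from metrics with the same geodesics are self-adjoint for it. This makes the problem linear and leads to the following theorem, which has no assumption on the step or the growth vector.

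\begin{thm}\label{Lich}(Projective Lichnerowicz--Obata Theorem)
Let $(M,\Delta,g)$ be a complete connected subriemannian manifold with $\Delta\neq TM$. A connected Lie group which acts on $M$ by projective transformations acts by affine transformations. If $M$ is compact, then it acts by isometries.
\end{thm}

The main result (Theorem \ref{main}) treats the full projective group. Together with the steps of its proof, it gives:
\begin{itemize}
\item a canonical warped product splitting, valid at every point and shared by all metrics with the given geodesics;
\item the sharp bound two for the index of the affine group, if $M$ is compact or real analytic;
\item the classification, up to coverings, of the complete manifolds on which this index exceeds two.
\end{itemize}

Section \ref{geod} fixes the terminology. Section \ref{proj} defines projective transformations and gives two examples. Section \ref{jac} states what Jacobi curves contribute, and Section \ref{results} states the main results. The remaining sections contain the proofs.

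Several ideas are borrowed from earlier work. The map between the two extremal flows is taken from \cite{Zel,JMZ1}. Comparing two invariant symplectic forms to get first integrals is due to Matveev and Topalov \cite{MT}. Equation (\ref{sinj}) is Sinjukov's \cite{Si} in the Riemannian case. Section \ref{proofmob} adapts the curvature argument of \cite{BKM} and the use of completeness in \cite{Ma1,KM}. The action on a pencil of metrics in Section \ref{proofmain} follows \cite{Ma1,Zeg,Ma2}. None of the Riemannian rigidity theorems is used in the proofs.

\bigskip

\begin{center}
\begin{tabular}{|l|r|}
\hline
\multicolumn{2}{|c|}{Notation}\\ \hline
$\Delta$, $m$ & the distribution and its rank\\ \hline
$p$, $u=p^\sharp$ & a covector and its velocity\\ \hline
$\theta$, $\omega$ & tautological and symplectic forms\\ \hline
$\Sigma$, $\Amp$ & unit covectors, ample unit covectors\\ \hline
$J_p(t)$ & the reduced Jacobi curve\\ \hline
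$A$, $L$, $\delta$ & the quantities in (\ref{defL})\\ \hline
$\Sol$ & the linear span of the tensors $L$\\ \hline
$X\odot Y$ & the operator $g(Y,\cdot)X+g(X,\cdot)Y$\\ \hline
$X\wedge Y$ & the operator $g(Y,\cdot)X-g(X,\cdot)Y$\\ \hline
\end{tabular}
\end{center}

\section{Subriemannian Geodesics and Ample Covectors}\label{geod}

In this section, we collect the facts on geodesics that are needed later. A general reference is \cite{Mo}.

Throughout, $M$ is a connected smooth manifold of dimension $n$, $\Delta$ is a bracket-generating distribution of constant rank $m<n$, and $g$ is a smooth inner product on $\Delta$. In particular, $m\geq2$. The manifold is \textit{complete} if its subriemannian distance is complete.

For a covector $p$, define $u=p^\sharp\in\Delta$ by $g(u,\cdot)=p|_\Delta$, and let $H(p)=\frac12g(u,u)$. Let $\pi:T^*M\to M$ be the projection, $\theta$ the tautological form, $\omega=d\theta$, and $i_{\vec H}\omega=-dH$. Let $X_1,\dots,X_m$ be a local orthonormal frame of $\Delta$, and let $\dot\gamma=\sum u_aX_a$. Consider covectors $p(t)$ along $\gamma$ which satisfy
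\begin{equation}\label{adj}
\frac{d}{dt}p(Y)=\sum_a u_a\,p([X_a,Y])\quad\text{for all vector fields }Y.
\end{equation}
The solutions with $p(X_a)=u_a$ are the trajectories of $\vec H$. They are called \textit{normal lifts}, and $\gamma$ is then a normal geodesic. The nonzero solutions which annihilate $\Delta$ are \textit{abnormal lifts}. Their existence does not depend on $g$. By a \textit{geodesic} we mean a horizontal curve whose short arcs have, after reparametrization, a normal or an abnormal lift. Normal geodesics are locally minimizing, and locally minimizing curves are geodesics.

Let $\Sigma=\{H=\frac12\}$. A covector $p\in\Sigma$ is \textit{ample} if the vertical vector fields of $T^*M$ and their iterated brackets with $\vec H$ span $T_pT^*M$. The set $\Amp$ of ample covectors is open in $\Sigma$.

\begin{thm}\cite[Proposition 5.23]{ABR}, \cite[Theorem 2.10]{JMZ1}
The set $\Amp$ is dense in every fibre of $\Sigma$.
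\end{thm}

Along a trajectory in $\Amp$, no nonzero tangent vector of $T^*M$ stays vertical under the flow for an interval of time. Indeed, such a vector would be $\omega$-orthogonal to all the above brackets. If $\nu(t)$ is an abnormal lift and $p(t)$ is a normal lift, then $p(t)+s\nu(t)$ is a normal lift for every $s$. It follows that the projection of a trajectory in $\Amp$ has no abnormal arc, and that its normal lift is unique.

For a distribution $E$, let $\Lie(E)$ be the module generated by its sections and their iterated brackets.

\begin{lem}\label{bracket}
If $E=E_1\oplus\dots\oplus E_r$ and $[E_i,E_j]\subset E$ for $i\neq j$, then $\Lie(E)=\sum_i\Lie(E_i)$.
\end{lem}

\begin{proof}
The module $E+\Lie(E_i)$ is stable under brackets with sections of $E_i$. By the Jacobi identity, it is stable under brackets with their iterated brackets. Hence $[E,\Lie(E_i)]\subset E+\Lie(E_i)$, and $\sum_i\Lie(E_i)$ is stable under brackets with sections of $E$.
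\end{proof}

\section{Projective Transformations and Examples}\label{proj}

In this section, we define the groups under study and show that they can differ.

\begin{defn}
A metric $\bar g$ on $\Delta$ is \textit{projectively equivalent} to $g$ if it has the same geodesics. It is \textit{affinely equivalent} to $g$ if, in addition, every normal geodesic of $g$ has constant $\bar g$-speed. A diffeomorphism $\varphi$ preserving $\Delta$ belongs to $\Proj$ (respectively $\Aff$) if $\varphi^*g$ is projectively (respectively affinely) equivalent to $g$.
\end{defn}

In particular, a diffeomorphism which preserves the family of locally minimizing curves is projective.

Given $\bar g$, define endomorphisms $A$, $L$ of $\Delta$ and a function $\delta$ by
\begin{equation}\label{defL}
\bar g=g(A\cdot,\cdot)=\delta^{-1}g(L^{-1}\cdot,\cdot),\qquad \delta=\det L=(\det A)^{-\frac1{m+1}}.
\end{equation}
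Determinants and traces are taken on $\Delta$ unless we say otherwise.

\begin{exa}\label{ex2}
Let $(M_1,\Delta_1,g_1)$ be compact, for instance $SU(2)$ with its standard contact structure. Let $(M_2,\Delta_2,g_2)$ be a copy of it. For a function $w(x)$ on the circle, put $P=1/(1+e^w)$ and
\[
g_w=P(1-P)\,dx^2+Pg_1+(1-P)g_2\quad\text{on }S^1\times M_1\times M_2 .
\]
The Hamiltonians of $g_1$ and $g_2$ are first integrals. Denote their values by $v_1^2/2$ and $v_2^2/2$, and use the parameter $s$ with $dt/ds=\sqrt{P(1-P)}$. The normal geodesics become the curves which follow normal geodesics of $M_1$ and $M_2$ with speeds $v_1e^{w/2}$ and $v_2e^{-w/2}$, while
\[
x''=-\tfrac12\partial_x\left(v_1^2e^w+v_2^2e^{-w}\right).
\]
Adding a constant to $w$ does not change this family of curves. Take $w=1+\sin x$ and $\varphi(x,z_1,z_2)=(-x,z_2,z_1)$. Then $\varphi^*g_w=g_{w-2}$. So $\varphi$ is projective, and the speeds along $S^1$ show that it is not affine.
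\end{exa}

\begin{exa}\label{exZ}
Let $\beta>1$ and $\ell>0$. Let $(M_1,\Delta_1,g_1)$ be complete, with a diffeomorphism $\varphi'$ such that $\varphi'^*g_1=g_1/\beta$. A dilation of the Heisenberg group is an example. Let $\lambda\geq0$ be a smooth function on $\Real$, not identically zero, such that
\begin{equation}\label{lambda}
\lambda(\tau+\ell)=\beta\lambda(\tau),\qquad\int_0^\ell\log\lambda\,d\tau=-\infty .
\end{equation}
For instance, $\lambda$ may vanish on an interval. On $\Real\times M_1$, let
\begin{equation}\label{exceptional}
g=\frac{d\tau^2}{(1+\lambda)^2}+\frac{g_1}{1+\lambda}.
\end{equation}
The sum $\sum_{j\geq0}(1+\beta^j\lambda)^{-1}$ differs from $\log(1+1/\lambda)/\log\beta$ by at most $1$. So the second condition in (\ref{lambda}) is equivalent to $\int_0^\infty d\tau/(1+\lambda)=\infty$, and hence to the completeness of $g$.

Up to reparametrization, the normal geodesics are the lines $\Real\times\{z\}$ and the curves $(\tau(s),z(s))$, where $z$ is a unit speed normal geodesic of $g_1$ and $\tau''=-\lambda'(\tau)/2$. The map $\varphi(\tau,z)=(\tau+\ell,\varphi'(z))$ preserves this family. The speeds along the lines show that no nonzero power of $\varphi$ is affine.
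\end{exa}

\begin{rem}
With $M_1=\Real$, the last example is a complete smooth Riemannian surface on which $\Aff$ has infinite index in $\Proj$. The bound two stated for complete Riemannian manifolds in \cite{Ma3} therefore appears to need a further hypothesis in the noncompact smooth case.
\end{rem}

\section{Jacobi Curves and Linearization}\label{jac}

In this section, we state the two results which replace the Levi-Civita connection. They are proved in Section \ref{prooflin}.

The form $\theta$ restricts to a contact form on $\Sigma$ with Reeb field $\vec H$. So $C=\ker\theta\cap T\Sigma$ is a symplectic bundle which is invariant under the flow. The vertical space
\[
V_p=\{v\in T^*_{\pi(p)}M\,|\,v(u)=0\}
\]
is Lagrangian in $C_p$. The (reduced) \textit{Jacobi curve} at $p$ is
\[
J_p(t)=de^{-t\vec H}\big(V_{e^{t\vec H}(p)}\big)\subset C_p .
\]
For a section $v$ of $V$ and a tangent vector $\xi$, we have
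\begin{equation}\label{mono}
\omega(v,\xi)=v(d\pi\,\xi),\quad d\pi[\vec H,v]=-v^\sharp,\quad\omega([\vec H,v],v)=g(v^\sharp,v^\sharp).
\end{equation}
The last identity says that the Jacobi curve is monotone. Its velocity is a degenerate quadratic form, but comparing the curve at three times gives a definite one.

\begin{thm}\label{inner}
Near each point of $\Amp$ there is a smooth inner product $b$ on $V$ with the following property. Let $R$ be any field of endomorphisms of $C$ over $\Amp$ which is invariant under the flow, preserves $V$, and satisfies $\omega(R\cdot,\cdot)=\omega(\cdot,R\cdot)$. Then $R|_V$ is self-adjoint for $b$.
\end{thm}

\begin{thm}\label{linear}(Linearization)
Let $\bar g$ be projectively equivalent to $g$, and let $\bar H$ be its Hamiltonian.
\begin{enumerate}
\item The tensor $L$ extends uniquely to a smooth automorphism of $TM$ such that $p\mapsto p\circ L^{-1}$ carries $\vec H$ to $\delta^{-1}\vec{\bar H}$.
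\item If $L=c\,\Id$ on a subbundle $E\subset\Delta$, with $c$ constant, then $L=c\,\Id$ on $\Lie(E)$.
\item Near each point there are a smooth complement $U$ of $\Delta$ and an inner product on $U$, both independent of $\bar g$, such that $L$ preserves $U$ and is self-adjoint on it.
\end{enumerate}
\end{thm}

By (1), the function $2\bar H(p\circ L^{-1})=\delta^2\bar g(u,u)$ is a first integral of $\vec H$. Hence $\bar g$ is affinely equivalent to $g$ if and only if $\delta$ is constant.

Write $L(g,\bar g)$ for the extended tensor. Let $\Sol$ be the linear span of all the $L(g,\bar g)$ with $g$ fixed. It contains $\Id$. By (\ref{defL}) and uniqueness,
\begin{equation}\label{cocycle}
L(g,\hat g)=L(\bar g,\hat g)\,L(g,\bar g).
\end{equation}
So the space attached to $\bar g$ is $\Sol\,L(g,\bar g)^{-1}$. For $\varphi\in\Proj$, put
\begin{equation}\label{action}
L_\varphi=L(g,\varphi^*g),\qquad \mathcal T_\varphi L=(\varphi^*L)L_\varphi .
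\end{equation}
Then $\mathcal T_\varphi L(g,\bar g)=L(g,\varphi^*\bar g)$, so $\mathcal T$ is a linear right action of $\Proj$ on $\Sol$. By (\ref{defL}), it preserves the cone of elements which are non-negative on $\Delta$ at every point.

\section{The Main Results and Their Consequences}\label{results}

In this section, we state the structure theorem and the global results built on it.

\begin{thm}\label{split}(Canonical Splitting)
There are distinct linear functionals $c_1,\dots,c_k$ on $\Sol$, $k\geq1$, such that the joint eigenspaces of $\Sol$ which are not contained in $\Delta$ are
\[
T_i=\{Y\in TM\,|\,LY=c_i(L)Y\text{ for all }L\in\Sol\}.
\]
The $T_i$ and $\Delta_i=T_i\cap\Delta$ are subbundles. Let $T_0=\Delta_0$ be the orthogonal complement of $\Delta_1\oplus\dots\oplus\Delta_k$ in $\Delta$.
\begin{enumerate}
\item Every point has a neighborhood $N\times M_1\times\dots\times M_k$, with factors tangent to $T_0,\dots,T_k$, in which
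\begin{equation}\label{warp}
g=g_0+f_1^2g_1+\dots+f_k^2g_k .
\end{equation}
Here $(N,g_0)$ is Riemannian (possibly a point), the $f_i$ are positive functions on $N$, and each $(M_i,\Delta_i,g_i)$ is subriemannian.
\item Each $L\in\Sol$ restricts on $T_0$ to a tensor on $N$. With $\Lambda_L=\frac12\grad\tr L$, it satisfies
\begin{equation}\label{base}
\nabla_XL=X\odot\Lambda_L,\qquad\Lambda_L=(L-c_i(L))\grad\log f_i
\end{equation}
on $N$, for $i=1,\dots,k$.
\item If $M$ is complete and simply connected, then $M=N\times M'$ globally. Here $N$ is complete, $M'$ is tangent to $T_1\oplus\dots\oplus T_k$, and (\ref{warp}) holds with metrics $g_i$ on the distributions $\Delta_i$ of $M'$.
\end{enumerate}
\end{thm}

\begin{rem}\label{facts}
We will use three consequences of this theorem. First, by the definition of $T_i$, the elements of $\Sol_i:=\ker c_i$ have no common kernel in any tangent space of $N$. Second, (\ref{base}) gives $2\Lambda_L=L\grad\log\delta$ for $L=L(g,\bar g)$. So affine equivalence means $\Lambda_L=0$. Third, by (\ref{cocycle}), the splitting is the same for all metrics projectively equivalent to $g$. Hence $\varphi\in\Proj$ preserves $T_0$ and permutes the other $T_i$. In case (3), it has the form $(\varphi_0,\varphi')$.
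\end{rem}

\begin{thm}\label{mobility}
If $g$ and $\bar g$ are complete, and are projectively but not affinely equivalent, then $\dim\Sol=2$.
\end{thm}

\begin{thm}\label{main}(The Projective Group)
Let $(M,\Delta,g)$ be complete, with $\Delta\neq TM$, and assume that $\Proj\neq\Aff$. Then $\Aff$ consists of homotheties, it is normal in $\Proj$, and $\Proj/\Aff$ is $\Z/2$ or $\Z$. In the second case, the universal cover of $M$ is one of the manifolds of Example \ref{exZ}.
\end{thm}

\begin{cor}\label{two}(Index Two)
If $M$ is compact, or complete and real analytic, then $\Aff$ has index at most two in $\Proj$.
\end{cor}

Thus the quotient is $\Z/2$ in Example \ref{ex2} and $\Z$ in Example \ref{exZ}. The last corollary fails for the round Riemannian sphere.

\begin{cor}\label{sphere}
Assume that $M$ is complete and that its universal cover is not a product of two manifolds of positive dimension (for instance, $M$ is a sphere). Then every metric projectively equivalent to $g$ is affinely equivalent to $g$.
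\end{cor}

\section{Proof of Theorems \ref{inner} and \ref{linear}}\label{prooflin}

\begin{proof}[Proof of Theorem \ref{inner}]
Choose linear Darboux coordinates on $C_p$ in which $J_p(t)=\{(v,B_tv)\}$ for small $t$, with $B_t$ symmetric and $B_0=0$. By (\ref{mono}), we can fix the signs so that $\dot B_t\geq0$. Suppose that $s<t$ and that the quadratic form $B_t-B_s$ vanishes on $v$. Then $\dot Bv=0$ on $[s,t]$, so $(v,B_sv)$ lies in the Jacobi curve throughout this interval. Ampleness gives $v=0$. Hence, for small $0<t_1<t_2$,
\begin{equation}\label{order}
0<B_{t_1}<B_{t_2},\qquad B_{t_1}^{-1}-B_{t_2}^{-1}>0 .
\end{equation}

Write $v\in V_p=J_p(0)$ as $v_1+v_2$ with $v_j\in J_p(t_j)$. The second coordinate of $v_1$ is $(B_{t_1}^{-1}-B_{t_2}^{-1})^{-1}v$. So $b(v,w)=\pm\omega(v_1,w)$ is an inner product for one choice of sign. With $t_1$ and $t_2$ fixed, it depends smoothly on $p$. The operator $R$ preserves each $J_p(t)$, so $(Rv)_1=Rv_1$. Therefore $b(Rv,w)=b(v,Rw)$.
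\end{proof}

The proof of Theorem \ref{linear} needs three lemmas. Let $\sigma=\sqrt{\bar g(u,u)}$, which is a function on $\Sigma$. The geodesic of $p\in\Amp$ is not abnormal near $t=0$. So its $\bar g$-arclength reparametrization has a unique normal lift for $\bar g$. Let $\Phi(p)$ be the initial value of this lift. The first lemma is essentially \cite[Proposition 3.4]{JMZ1}.

\begin{lem}\label{orbital}
The map $\Phi:\Amp\to\{\bar H=\frac12\}$ is smooth and preserves fibres. It carries $\vec H$ to $\sigma\vec{\bar H}$, and
\begin{equation}\label{Phi}
\Phi(p)(Y)=\sigma^{-1}p(AY)
\end{equation}
for all $Y$ in $\Delta$.
\end{lem}

\begin{proof}
Everything except smoothness follows from the uniqueness of lifts. Write $\dot\gamma=\sum w_a(t)\bar X_a$ in a $\bar g$-orthonormal frame, and let $F_t$ be the flow of this time-dependent vector field. By (\ref{adj}),
\[
\Phi(p)\big(dF_t^{-1}\bar X_a(\gamma(t))\big)=w_a(t)/|w(t)|.
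\]
Since $\gamma$ is not abnormal, the vectors on the left span $T_{\pi(p)}M$. Choose $n$ of them which form a basis. This gives an invertible linear system for $\Phi(p)$ whose coefficients are smooth in $p$.
\end{proof}

Let $\bar\theta=\Phi^*\theta$ and $\bar\omega=d\bar\theta$. By Lemma \ref{orbital}, $i_{\vec H}\bar\omega=0$, so $\bar\omega$ is invariant under the flow. It also vanishes on $V$. Hence the operator $R$ on $C$ defined by $\bar\omega=\omega(R\cdot,\cdot)$ satisfies the assumptions of Theorem \ref{inner}. In particular, $R|_V$ is diagonalizable. The spectrum of $R$ is constant along trajectories in $\Amp$.

The space $V_p$ is dual to $\ker p$. By (\ref{mono}), $Rv$ and $d\Phi(v)$ agree on $\ker p$. Differentiating (\ref{Phi}), we find that the transpose of $R|_V$ satisfies
\begin{equation}\label{Rstar}
R^*Y=\sigma^{-1}\big(AY-\sigma^{-2}p(AY)Au\big)
\end{equation}
for $Y$ in $u^\perp:=\Delta\cap\ker p$. Call this operator $A_u$. It is a $g$-symmetric operator on $u^\perp$, and $(Rv)^\sharp=A_uv^\sharp$.

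Let $O\subset M$ be the open dense set on which the number of distinct eigenvalues of $A$ is locally constant. Locally on $O$, let $a_j$ be these eigenvalues and $E_j$ their eigenbundles.

\begin{lem}\label{integral}
The function $\sigma^2\delta^2$ is a first integral of $\vec H$. Over $O$, the modules $\Lie(E_j)$ together span $TM$.
\end{lem}

\begin{proof}
The ordered eigenvalues of $A_u$ are continuous and belong to the spectrum of $R$. So they are first integrals on $\Amp$. Their product is $\sigma^{-m-1}\det A=(\sigma\delta)^{-m-1}$. By density and homogeneity, $I=\delta^2g(Au,u)$ is a first integral on all of $T^*M$.

Take an orthonormal frame with $AX_\mu=\alpha_\mu X_\mu$. In the identity $\vec HI=0$, replace $p$ by $p+\nu$, where $\nu$ annihilates $\Delta$. By (\ref{adj}), this gives
\[
\sum_{\mu<\mu'}(\alpha_\mu-\alpha_{\mu'})\,u_\mu u_{\mu'}\,\nu([X_\mu,X_{\mu'}])=0 .
\]
Hence $[E_i,E_j]\subset\Delta$ for $i\neq j$, and Lemma \ref{bracket} applies.
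\end{proof}

\begin{lem}\label{key}
Over $O$, we have $\Phi(p)(Y)=\sigma^{-1}a_j\,p(Y)$ for all $Y\in\Lie(E_j)$.
\end{lem}

\begin{proof}
If $E_j$ has rank one, this is (\ref{Phi}). Otherwise, $\rho=a_j/\sigma$ is an eigenvalue of $A_u$, since $A_u=\rho\,\Id$ on $E_j\cap u^\perp$. So $\vec H\rho=0$. By continuity, it is enough to work on the open dense subset of $\Amp$ where $p|_{E_j}\neq0$ and the multiplicity of $\rho$ in $R|_V$ is locally constant.

Let $w(p)\in E_j\cap u^\perp$ depend smoothly on $p$. Lift it to a section of $V$ and apply the spectral projector of $R|_V$ for $\rho$. Since $R|_V$ is diagonalizable, the result is a smooth section $v$ with
\[
Rv=\rho v,\qquad v^\sharp=w .
\]
The bundle $C$, the operator $R$, and the function $\rho$ are invariant under the flow. So $\xi=-[\vec H,v]$ lies in $C$ and satisfies $R\xi=\rho\xi$. By (\ref{mono}), $d\pi\,\xi=w$. We have $v\rho=0$ because $g(Au,w)=0$, and therefore $\xi\rho=0$.

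Put $\vartheta=\bar\theta-\rho\theta$, so that $d\vartheta=\bar\omega-\rho\omega-d\rho\wedge\theta$. The above facts give
\begin{equation}\label{kernel}
i_vd\vartheta=i_\xi d\vartheta=0 .
\end{equation}
For a vector field $Y$ on $M$, let $\vartheta_Y(p)=(\Phi(p)-\rho p)(Y)$. This equals $\vartheta(\tilde Y)$ for any lift $\tilde Y$ of $Y$ to $\Sigma$. Since $v$ and $[v,\tilde Y]$ are vertical, (\ref{kernel}) gives
\begin{equation}\label{vert}
v\,\vartheta_Y=0\quad\text{for every }Y.
\end{equation}

By (\ref{Phi}), $\vartheta_X\equiv0$ for sections $X$ of $E_j$. It remains to show that $\vartheta_Y\equiv0$ implies $\vartheta_{[X,Y]}\equiv0$. For such $X$ and $Y$, and any lifts,
\[
\vartheta_{[X,Y]}=-d\vartheta(\tilde X,\tilde Y).
\]
At a given $p$, this is linear in the value of $X$ at $\pi(p)$. If $p(X)=0$, we can choose $w(p)=X$ and $\tilde X(p)=\xi(p)$, so it vanishes by (\ref{kernel}). Hence
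\[
\vartheta_{[X,Y]}(p)=\chi(p)\,p(X)
\]
for a smooth function $\chi$ independent of $X$. Apply $v$ and use (\ref{vert}):
\[
0=(v\chi)\,p(X)+\chi\,g(w,X).
\]
Taking $X=w(p)\neq0$ at the given point, we get $\chi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Over $O$, write a tangent vector as $Y=\sum Y_j$, where $Y_j$ is a value of $\Lie(E_j)$. Put $AY=\sum a_jY_j$. This is well defined by Lemma \ref{key}, since the ample covectors span each cotangent space. The extended $A$ is diagonalizable, and (\ref{Phi}) holds over $O$ for all $Y\in TM$.

Near any point of $M$, choose a coframe $p_1,\dots,p_n$ of sections of $\Amp$. The equations $p_l\circ A=\sigma\Phi(p_l)$ extend $A$ smoothly to that neighborhood. By continuity, (\ref{Phi}) holds on $\Amp$ for all $Y\in TM$. So (\ref{Rstar}) holds for all $Y\in\ker p$. The characteristic polynomial of $A|_\Delta$ annihilates $A$ over $O$, and hence everywhere. So $A$ is invertible.

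Put $L=\delta^{-1}A^{-1}$. Then $p\circ L^{-1}=\sigma\delta\,\Phi(p)$, and $\sigma\delta$ is a first integral. This proves (1) on $\Amp$, and on $T^*M$ by density and homogeneity. Uniqueness follows from the uniqueness of lifts. Part (2) holds over $O$ by construction, and everywhere by continuity.

For (3), give $\ker p$ the inner product dual to $b$. Let $U_p$ be the orthogonal complement of $u^\perp$ in $\ker p$. It is a complement of $\Delta$ which does not depend on $\bar g$. Since $R^*$ is self-adjoint and preserves $u^\perp$, the space $U_p$ is spanned by eigenvectors $Y\notin\Delta$ of $R^*$. By (\ref{Rstar}), each of them satisfies
\[
(A-s)Y=\sigma^{-2}p(AY)\,Au
\]
for some number $s$.

Assume that $\pi(p)\in O$ and that $u$ has a nonzero component in every $E_j$. Reducing modulo $\Delta$ shows that $s=a_j$ for some $j$. Projecting to the $a_j$-eigenspace of $A$ then gives $p(AY)=0$. Hence $A=\sigma R^*$ on $U_p$. By continuity, this holds wherever $b$ is defined. Finally, take $U_x=U_{p(x)}$ for a local section $p(x)$ of $\Amp$.
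\end{proof}

\section{Proof of Theorem \ref{split}}

We first work on a connected open set with a complement $U$ as in Theorem \ref{linear}. For sections $X,Y$ of $\Delta$ and $W$ of $U$, let $\Omega(X,Y)$ and $\nabla_XW$ be the $U$-components of $[X,Y]$ and $[X,W]$. The Koszul formula gives a unique metric connection $\nabla$ on $\Delta$, defined in horizontal directions, such that
\[
[X,Y]=\nabla_XY-\nabla_YX+\Omega(X,Y).
\]
Describe a covector $p$ by $u$ and $\nu=p|_U$. By (\ref{adj}), the trajectories of $\vec H$ satisfy
\begin{equation}\label{geq}
\nabla_uu=\mathcal J_\nu u,\qquad\nabla_u\nu=q(u),
\end{equation}
where $g(\mathcal J_\nu X,Y)=\nu(\Omega(X,Y))$, and $q$ is quadratic in $u$ and independent of $\nu$.

\begin{lem}\label{equations}
Every $L\in\Sol$ is parallel on $U$. For $X,Y\in\Delta$, it satisfies $\Omega(X,LY)=L\Omega(X,Y)$ and
\begin{equation}\label{sinj}
\nabla_XL=X\odot\Lambda_L\quad\text{on }\Delta,
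\end{equation}
where $\Lambda_L$ is half the horizontal gradient of $\tr L$.
\end{lem}

\begin{proof}
The assertions are linear in $L$, so let $L=L(g,\bar g)$. Let $\bar\nabla$ be the connection of $\bar g$ for the same $U$. The difference $\Gamma=\bar\nabla-\nabla$ on $\Delta$ is a symmetric tensor. By Theorem \ref{linear}, the pair $(\delta u,\nu\circ L^{-1})$ solves (\ref{geq}) for $\bar g$ in the time $d\bar t=dt/\delta$. The terms linear in $\nu$ in the second equation give $\nabla L=0$ on $U$. The first equation reads
\[
g\big(\mathcal J_\nu u+\Gamma(u,u)+(u\log\delta)u,\;L^{-1}Y\big)=\nu\big(L^{-1}\Omega(u,Y)\big).
\]
The terms linear in $\nu$ give the identity for $\Omega$. The other terms give
\begin{equation}\label{weyl}
\Gamma(X,Y)=(X\psi)Y+(Y\psi)X,\qquad\psi=-\tfrac12\log\delta .
\end{equation}
Given (\ref{weyl}), the equation $\bar\nabla\bar g=0$ for $\bar g=e^{2\psi}g(L^{-1}\cdot,\cdot)$ is equivalent to $\nabla_X(L^{-1})=L^{-1}X\odot\grad\psi$. This says that $\nabla_XL=-X\odot L\grad\psi$. Taking the trace identifies $-L\grad\psi$ with $\Lambda_L$.
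\end{proof}

For $L,L'\in\Sol$, both $LL'\Omega(X,Y)$ and $L'L\Omega(X,Y)$ are equal to $\Omega(LX,L'Y)$. So the kernel $U'$ of $[L,L']$ in $U$ is a parallel subbundle which contains the values of $\Omega$. Then $\Delta\oplus U'$ is stable under brackets with sections of $\Delta$, and hence $U'=U$.

Thus $\Sol$ acts on $U$ by commuting, self-adjoint, parallel operators. Therefore $U=U_1\oplus\dots\oplus U_k$, where the $U_i$ are parallel joint eigenbundles with constant joint eigenvalues $c_i$. These are the joint eigenvalues of $\Sol$ on $TM/\Delta$, so they are defined globally. We have $T_i=\Delta_i\oplus U_i$.

The orthogonal complement $\Delta_i^\perp$ of $\Delta_i$ in $\Delta$ is the sum of the spaces $S\Delta$ with $S\in\Sol_i$. So the $U_i$-component $\Omega_i$ of $\Omega$ satisfies
\begin{equation}\label{levi}
\Omega_i(\Delta_i^\perp,\cdot)=0 .
\end{equation}
The next lemma excludes collisions with the eigenvalues $c_i$. Its analogue for constant eigenvalues in Riemannian geometry is false on the round sphere.

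\begin{lem}\label{rank}
The dimension of $\Delta_i(x)$ is positive and independent of $x$.
\end{lem}

\begin{proof}
For $p\in\Sigma$, let $\mu(p)$ be the dimension of
\[
\{w\in u^\perp\,|\,Sw\in\Real u\text{ for all }S\in\Sol_i\}.
\]
By Lemma \ref{equations}, the skew operator $\mathcal J_\nu$ commutes with $\Sol$. Along a trajectory of $\vec H$, transport vectors by $\nabla_u-\mathcal J_\nu$. Then $u$ is parallel. By (\ref{sinj}), $g(Sw,w')$ is constant for parallel $w,w'\in u^\perp$. Hence $\mu$ is constant along trajectories. Since $Sw\in\Delta_i^\perp$, we also have
\begin{equation}\label{mu}
\mu(p)=\dim\Delta_i(\pi(p))-1\quad\text{if }u\notin\Delta_i^\perp .
\end{equation}

Along a trajectory in $\Amp$, we have $\Omega_i(u,\cdot)\neq0$ for a dense set of times. Otherwise, on some interval, a nonzero parallel section of $U_i^*$ would be an abnormal lift, after extension by zero on $\Delta$ and on the other $U_j$. By (\ref{levi}), $u\notin\Delta_i^\perp$ at these times. In particular, $\Delta_i\neq0$ on a dense set. By upper semicontinuity of the dimension, $\Delta_i\neq0$ everywhere.

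Fix $x$ and an ample covector $p_0$ at $x$. By (\ref{order}), for a small $t_0>0$, the map $(t,p)\mapsto\pi(e^{t\vec H}(p))$ on $\Real\times\Sigma_x$ is a diffeomorphism near $(t_0,p_0)$. The same holds on $\Real\times\Sigma_y$ for $y$ near $x$, and the images contain a common open set $W$. The conditions $u(0)\notin\Delta_i^\perp$ and $\Omega_i(u(t),\cdot)\neq0$ hold for an open dense set of these $(t,p)$. By (\ref{mu}), $\dim\Delta_i=\dim\Delta_i(y)$ on an open dense subset of $W$. Hence $\dim\Delta_i(y)=\dim\Delta_i(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $Y$ be a section of $\Delta_i$, $i\geq1$, and let $S\in\Sol_i$. Differentiating $SY=0$ in a horizontal direction $X$ gives
\[
-S\nabla_XY=g(\Lambda_S,Y)X+g(X,Y)\Lambda_S .
\]
Putting $X=Y$ and pairing with $Y$, we get $\Lambda_S\perp\Delta_i$. Since $\Lambda_{\Id}=0$, it follows that every $\Lambda_L$ lies in $\Delta_0$.

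For a unit section $Y$, let $Z_i$ be the component of $-\nabla_YY$ in $\Delta_i^\perp$. It is the unique vector in $\Delta_i^\perp$ such that $SZ_i=\Lambda_S$ for all $S\in\Sol_i$. Its $\Delta_0$-component has the same property, so $Z_i\in\Delta_0$. We conclude that
\begin{equation}\label{umbilic}
\Lambda_L=(L-c_i(L))Z_i,\qquad\nabla_XY+g(X,Y)Z_i\in\Delta_i
\end{equation}
for all $X\in\Delta$ and all sections $Y$ of $\Delta_i$.

By (\ref{umbilic}), each of $\Delta_0,\dots,\Delta_k$ is parallel in the directions of $\Delta_0$. Together with (\ref{levi}), this shows that $\Delta_0$ is integrable and that $\nabla$ is the Levi-Civita connection of its leaves. The same two formulas give
\begin{equation}\label{mixed}
[\Delta_i,\Delta_j]\subset\Delta_i+\Delta_j,\qquad0\leq i<j\leq k .
\end{equation}
By Theorem \ref{linear}(2), $\Lie(\Delta_i)$ takes values in $T_i$. By Lemma \ref{bracket}, these modules together span $TM$, so $\Lie(\Delta_i)$ spans $T_i$. Applying Lemma \ref{bracket} to partial sums, we see that every partial sum of the $T_i$ is integrable. This gives product charts with connected factors.

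Let $X$ be a section of $\Delta_j$, and let $i\neq j$. By (\ref{mixed}), the projection of $\Delta_i$ to the $i$-th factor is constant along the flow of $X$. By the Chow--Rashevskii theorem in the other factors, $\Delta_i$ comes from a distribution on the $i$-th factor. If $Y$ is a section of that distribution, then $[X,Y]\in\Delta_j$, and
\begin{equation}\label{deriv}
Xg(Y,Y)=2g(\nabla_YX,Y)=-2g(X,\nabla_YY).
\end{equation}

For $i=0$, this vanishes. In that case $\nabla_XY=[X,Y]+\nabla_YX\in\Delta_j$, so (\ref{sinj}) also gives $Xg(LY,Y)=0$. Hence $g|_{\Delta_0}$ and $L|_{\Delta_0}$ are tensors on $N$, and so are $\Lambda_L$ and all the $Z_i$.

For $i\geq1$, the right side of (\ref{deriv}) is $2g(Z_i,X)g(Y,Y)$. Hence $Z_i=\grad\log f_i$ for a positive function $f_i$ on $N$, and $f_i^{-2}g|_{\Delta_i}$ is a metric on the $i$-th factor. This proves (1) and (2).

For (3), we use the method of rectangles of \cite{BH}. Let $\mathcal F$ and $\mathcal F'$ be the foliations tangent to $T_0$ and to $T_1\oplus\dots\oplus T_k$. Take a piecewise smooth path $\gamma$ in a leaf of $\mathcal F$ and a path $\eta$ in a leaf of $\mathcal F'$, with the same initial point. A \textit{rectangle} is a continuous map $r(t,s)$ with $r(\cdot,0)=\gamma$ and $r(0,\cdot)=\eta$, whose $t$-lines lie in leaves of $\mathcal F$ and whose $s$-lines lie in leaves of $\mathcal F'$.

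In a product chart, a rectangle is locally a product of two paths. So it is unique, and it exists for small $t$ and all $s$. By (\ref{warp}), all its $t$-lines have the same speed as $\gamma$. If it exists for $t<t_*$, then by completeness $r(t,\cdot)$ converges uniformly as $t\to t_*$. Covering the limit path by finitely many product charts continues the rectangle. So rectangles always exist.

The corner $r(1,1)$ depends only on the homotopy classes of $\gamma$ and $\eta$ in their leaves. It defines a local diffeomorphism $\Psi:N\times M'\to M$ which respects the foliations, where $N$ and $M'$ are the universal covers of the two leaves through a base point. Rectangles can be traversed backwards, so $\Psi$ restricts on each slice to a covering of a leaf.

Take a product chart with simply connected factors and a point of its preimage. Lift the two plaques through the image point to the two slices. By uniqueness of rectangles, $\Psi$ maps the product of these lifts diffeomorphically onto the chart. So $\Psi$ is a covering, and hence a diffeomorphism. The $f_i$ are now defined globally on the simply connected manifold $N$. Finally, $N$ is complete, because its slices are closed and isometrically embedded in $M$.
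\end{proof}

\section{Proof of Theorem \ref{mobility}}\label{proofmob}

We may pass to the universal cover, since this can only enlarge $\Sol$. By Remark \ref{facts}, some $\Lambda_L$ is nonzero. So $\dim\Sol\geq2$, and by (\ref{base}) none of the $f_i$ is constant. Put $f=f_1$ and $Z=\grad\log f$. All computations below take place on $N$.

\begin{lem}\label{obata}
If $\dim\Sol\geq3$, then $\nabla^2f=\kappa fg_0$ for a constant $\kappa$.
\end{lem}

\begin{proof}
Each $S\in\Sol_1$ satisfies the linear equation $\nabla_XS=X\odot SZ$. So if $S$ vanishes on one tangent space of $N$, then it vanishes on $TN$. In that case (\ref{base}) gives $c_i(S)=0$ for all $i$, and $S=0$. Therefore, on each $T_xN$, the operators in $\Sol_1$ form a space of dimension at least two.

Let $Q=f^{-1}\nabla^2f$, regarded as a symmetric operator. Differentiating $\Lambda_S=SZ$ gives
\[
\nabla_X\Lambda_S=g_0(\Lambda_S,Z)X+SQX .
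\]
Since $\Lambda_S$ is a gradient, $S$ commutes with $Q$. Let $\mathcal R$ be the curvature operator of $N$, so that $\mathcal R(X\wedge Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. It is a symmetric operator on skew endomorphisms $w$. The Ricci identity for $S$ reads
\begin{equation}\label{ricci}
[\mathcal R(w),S]=-[w,SQ].
\end{equation}

Suppose that $Q$ is not scalar at $x$. Let $F_a$ be its eigenspaces, $q_a$ its eigenvalues, and $S_a=S|_{F_a}$. Fix $a\neq b$, and identify $\mathrm{Hom}(F_b,F_a)$ with the corresponding block of skew endomorphisms. Let $\mathcal R_{ab}$ be the compression of $\mathcal R$ to this block. Put $l_Sw=S_aw$ and $r_Sw=wS_b$. These three operators are symmetric. With $G=(\mathcal R_{ab}+q_b)/(q_b-q_a)$, equation (\ref{ricci}) gives
\[
(l_S-r_S)G=l_S=G(l_S-r_S),
\]
where the second identity is the transpose of the first. Computing $(l_S-r_S)G(l_{S'}-r_{S'})$ in two ways, we get $l_Sr_{S'}=l_{S'}r_S$. That is,
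\[
S_a\otimes S'_b=S'_a\otimes S_b\quad\text{for all }S,S'\in\Sol_1 .
\]
Since $\Sol_1$ has no common kernel, we can choose $S$ with all $S_a\neq0$. Then every $S'$ is a multiple of $S$ at $x$, which is a contradiction. So $Q=\kappa\,\Id$ for a function $\kappa$.

By (\ref{ricci}), the values of $\hat{\mathcal R}=\mathcal R+\kappa$ commute with $\Sol_1$. At a given point, choose a non-scalar $S\in\Sol_1$ and eigenvectors $X,Y$ of $S$ with different eigenvalues. Then $X\wedge Y$ is orthogonal to the image of the symmetric operator $\hat{\mathcal R}$, so it lies in its kernel. Using $\nabla^2f=\kappa fg_0$, we get
\[
0=\hat{\mathcal R}(X\wedge Y)\grad f=f\big((X\kappa)Y-(Y\kappa)X\big).
\]
Hence $d\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mobility}]
Suppose that $\dim\Sol\geq3$. Along a unit speed geodesic of $N$, defined for all $t\in\Real$, put $y=f^{-2}$ and $d\tau=y\,dt$. Then
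\[
\frac{d^2y}{d\tau^2}=2(\dot f^2-f\ddot f),
\]
which is constant by Lemma \ref{obata}. So $y$ is a polynomial in $\tau$ of degree at most two. It is positive on the interval $I$ swept out by $\tau$, and $\int d\tau/y$ diverges at both ends of $I$. Hence $y$ vanishes at each finite end of $I$, and has degree at most one if $I$ is unbounded. Whether $I$ is bounded, a half-line, or $\Real$, it follows that $I$ determines $y$ up to a constant factor.

The same applies to $\bar g$, which is complete and has the same splitting and the same $\dim\Sol$. By (\ref{weyl}), our curve is a geodesic of $\bar g_0$ with $d\bar t=\mathrm{const}\cdot dt/\delta$. By (\ref{defL}), $\bar y=\mathrm{const}\cdot\delta y$. So $\bar\tau$ is an affine function of $\tau$, and therefore $\bar y/y$ is constant. Thus $\delta$ is constant along all geodesics of $N$. The metrics are then affinely equivalent, which is a contradiction.
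\end{proof}

\section{Proof of Theorem \ref{main} and its Consequences}\label{proofmain}

Lifting transformations to the universal cover reduces Theorem \ref{main} to the simply connected case, since the nontrivial subgroups of $\Z/2$ and $\Z$ are again of this form. So let $M=N\times M'$ as in Theorem \ref{split}, and assume that $\Proj\neq\Aff$.

The pullback of $g$ by a projective transformation is complete. By Theorem \ref{mobility}, $\Sol$ is spanned by $\Id$ and an element $S$ of $\Sol_1$, and $\Lambda_S\neq0$. Hence $\varphi$ is affine if and only if $L_\varphi$ is a multiple of $\Id$, that is, if and only if $\varphi$ is a homothety.

\begin{lem}\label{hyper}
Let $\varphi\in\Proj\setminus\Aff$ and $\det\mathcal T_\varphi>0$. Then $k=1$, and $M$ together with $\varphi$ or $\varphi^{-1}$ is as in Example \ref{exZ}. Moreover, $\Sol_1$ is spanned by the tensor $P$ which equals $1/(1+\lambda)$ on $TN$ and $0$ on $T_1$.
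\end{lem}

\begin{proof}
By Remark \ref{facts} and (\ref{action}), the transpose of $\mathcal T_\varphi$ permutes the rays $\Real_+c_i$. These rays lie in the half-plane $\{c(\Id)>0\}$, and their angular order is preserved. So each of them is fixed. Hence $\Theta=\mathcal T_\varphi/c_1(L_\varphi)$ satisfies
\[
\Theta S=\beta^{-1}S,\qquad\Theta\,\Id=\Id+sS,
\]
with $\beta>0$ and $s\neq0$.

The tensors $\Theta^j\Id$ are positive on $\Delta$ for all $j\in\Z$. This excludes $\beta=1$, and after replacing $\varphi$ by its inverse we may assume that $\beta>1$. Put $P=sS/(\beta^{-1}-1)$. Then $\Theta$ fixes $\Id-P$, and
\[
\Theta^j\Id=(\Id-P)+\beta^{-j}P .
\]
So $0\leq P\leq\Id$. By Remark \ref{facts}, $P$ is invertible on $TN$. If $k\geq2$, then $c_2$ is an eigenvector of the transpose of $\Theta$ which is not proportional to $c_1$. In that case $c_2(\Id-P)=0$, so $\Id-P$ is also invertible on $TN$.

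For the rest of the proof, determinants and traces are taken on $TN$. Define
\[
h=\frac{g_0(P^{-1}\cdot,\cdot)}{\det P},\qquad\lambda=\tr(P^{-1}-\Id)\geq0 .
\]
The function $\lambda$ is not identically zero, because $\Lambda_P\neq0$. We have
\begin{equation}\label{compare}
\det P\leq\frac1{1+\lambda},\qquad g_0\leq\frac h{1+\lambda}.
\end{equation}
In particular, $h$ is complete. Since $P$ satisfies (\ref{base}), the computation after (\ref{weyl}) can be read backwards. It shows that $h$ has the same geodesics as $g_0$, and that the two arclengths are related by $dt=\mathrm{const}\cdot\det P\,d\tau$.

By (\ref{action}), $\varphi^*P=\beta^{-1}P(\Theta\Id)^{-1}$ and $\varphi^*(\Id-P)=(\Id-P)(\Theta\Id)^{-1}$. The determinants of $L_\varphi$ on $\Delta$ and on $TN$ differ by a constant factor. With (\ref{defL}), this gives
\[
\varphi_0^*h=\math{}\mathrm{const}\cdot h,\qquad\lambda\circ\varphi_0=\beta\lambda .
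\]

\textit{Step 1: $\varphi_0$ is an isometry of $h$.} Otherwise, one of $\varphi_0^{\pm1}$ is a contraction with ratio $a<1$ and has a fixed point $o$. Its differential $D$ at $o$ is $a$ times an orthogonal map. The smooth function $\hat\lambda=\lambda\circ\exp^h_o$ on $T_oN$ satisfies $\hat\lambda\circ D=\beta^{\pm1}\hat\lambda$. So its derivatives of order $j$ satisfy
\[
|d^j\hat\lambda(x)|=(a^j\beta^{\mp1})^l\,|d^j\hat\lambda(D^lx)|\quad\text{for all }l\geq0 .
\]
Letting $l\to\infty$, we see that they vanish for large $j$. Thus $\hat\lambda$ is a polynomial. It is non-constant and non-negative, so it grows at least quadratically along some ray. By (\ref{compare}), the corresponding geodesic ray has finite $g_0$-length $\mathrm{const}\cdot\int\det P\,d\tau$. But $\lambda$ is unbounded on it, which contradicts the completeness of $g_0$.

\textit{Step 2: the set $\{\lambda>0\}$ is disconnected.} Otherwise, join a point $x$ of this set to $\varphi_0(x)$ by a path inside the set. By Step 1 and (\ref{compare}), the image of this path under $\varphi_0^j$ has $g_0$-length $O(\beta^{-j/2})$. The images for $j\geq0$ form a path of finite length on which $\lambda$ is unbounded. This is again impossible. In particular, $\lambda$ has zeros. At a zero, $P=\Id$ on $TN$, and so $k=1$.

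\textit{Step 3: $\dim N=1$.} Suppose that $\dim N\geq2$, and let $\lambda$ be positive at $x$ and $x'$. By (\ref{base}), the restriction of the form $g_0((\Id-P)\cdot,\cdot)$ to $\dot\gamma^\perp$ is parallel along each geodesic $\gamma$ of $g_0$. If this restriction is nonzero at one point, then $\gamma$ stays in $\{\lambda>0\}$. At $x$, the form is non-negative and nonzero. So the restriction is nonzero for all geodesics through $x$ with at most one exception. The exceptional geodesic has measure zero. Hence $x$ is joined inside $\{\lambda>0\}$ to points arbitrarily close to $x'$, which contradicts Step 2.

Therefore $(N,h)=(\Real,d\tau^2)$, and $P=1/(1+\lambda)$ on $TN$. This gives $g_0=d\tau^2/(1+\lambda)^2$. By (\ref{base}), $f_1^2$ is a constant multiple of $1/(1+\lambda)$. So $g$ has the form (\ref{exceptional}).

Since $\beta^2\neq1$, the isometry $\varphi_0$ is not a reflection. It is therefore a translation, by $\ell>0$ for a suitable orientation. The ratio of the eigenvalues of $L_\varphi$ on $TN$ and on $\Delta_1$ is $(1+\beta\lambda)/(\beta(1+\lambda))$. Comparing this with (\ref{defL}) gives $\varphi'^*g_1=g_1/\beta$. Finally, the completeness of $g$ gives that of $g_1$, as well as the second condition in (\ref{lambda}).
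\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The transformations with $\det\mathcal T_\varphi>0$ form a subgroup of index at most two. If all of them are affine, then this subgroup is $\Aff$, and the quotient is $\Z/2$.

Otherwise, Lemma \ref{hyper} applies. The eigenvalues of $P$ lie in $[0,1]$, and both $0$ and $1$ are attained. So the cone of non-negative elements of $\Sol$ is generated by $P$ and $\Id-P$. Every $\mathcal T_\psi$, $\psi\in\Proj$, preserves this cone. Since $k=1$, it also preserves the line $\Sol_1=\Real P$. Hence it is diagonal in the basis $P$, $\Id-P$, with positive entries.

The ratio of the second entry to the first is a homomorphism $\beta:\Proj\to\Real_+$ with kernel $\Aff$. If $\beta(\psi)\neq1$, the proof of Lemma \ref{hyper} applies to $\psi$ with the same $P$. So $\psi_0$ is a translation and $\lambda\circ\psi_0=\beta(\psi)\lambda$. The translations which multiply $\lambda$ by a constant preserve its zero set, which is closed, nonempty, and different from $\Real$. They therefore form a discrete, and hence cyclic, group. It follows that the image of $\beta$ is infinite cyclic.
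\end{proof}

\begin{proof}[Proof of Corollaries \ref{two} and \ref{sphere}]
Suppose that $\Proj/\Aff=\Z$. The tensor $P$ is a linear combination of $\Id$ and $L_\varphi$, for any non-affine projective transformation $\varphi$ of $M$. So $\tr P=1/(1+\lambda)$ descends to $M$. It is positive with infimum zero, and therefore $M$ is not compact.

On the universal cover, the lines $\Real\times\{z\}$ are normal geodesics. Vary $z$ in a direction of $\Delta_1$. This gives a solution of the linearized Hamiltonian flow whose projection to $M$ is horizontal, with squared norm $\mathrm{const}/(1+\lambda)$. If the structure were real analytic, then $\lambda$ would be an analytic function of the arclength, and hence of $\tau$. Then $\log\lambda$ would be locally integrable, contrary to (\ref{lambda}). This proves Corollary \ref{two}.

In Corollary \ref{sphere}, the factor $N$ of the universal cover is a point. So all the $\Lambda_L$ vanish.
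\end{proof}

\begin{proof}[Proof of Theorem \ref{Lich}]
A connected Lie group is generated by its one-parameter subgroups. Since $\Real$ is divisible, it has no nontrivial homomorphism to $\Z/2$ or $\Z$. So the first assertion follows from Theorem \ref{main}.

Now let $M$ be compact, and let $\varphi_t$ be an affine flow. By continuity, it preserves each $T_i$. So it preserves each component $X_i\in T_i$ of its generator. By (\ref{weyl}), $X_0$ is an affine vector field on each leaf of $T_0$. Along a geodesic $\gamma$ of such a leaf, $g(X_0,\dot\gamma)$ is then a bounded affine function on $\Real$, and hence constant. Therefore $X_0$ is a Killing field on the leaves, and $\varphi_t^*g=g$ on $\Delta_0$.

For $i\geq1$, we have $\varphi_t^*g=e^{2b_it}g$ on $\Delta_i$ for a constant $b_i$, because $\delta$ and $c_i(L_{\varphi_t})$ are constant on $M$. Suppose that $b_i\neq0$. Then $L_{\varphi_1}-c_i(L_{\varphi_1})$ is a nonzero scalar on $\Delta_0$. Since $\varphi_1$ is affine, (\ref{base}) shows that $f_i$ is constant.

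Let $\varrho_s(x)$ be the subriemannian distance, inside the leaf of $T_i$, from $x$ to its image under the time $s$ flow of $X_i$. For small $s$, this function is bounded, as one sees in finitely many product charts. The two flows commute, so $\varrho_s\circ\varphi_t=e^{b_it}\varrho_s$ for all $t$. Hence $\varrho_s=0$ and $X_i=0$. In a product chart, the flow $\varphi_t$ then fixes the $M_i$-coordinate. As $f_i$ is constant, (\ref{warp}) gives $b_i=0$, a contradiction. So every $\varphi_t$ is an isometry.
\end{proof}

\end{document}
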